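\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tO}{\tilde O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}

\title{Matroid Intersection with $\tO(n+r^{5/3})$ Rank Queries\\ through Learned Imprecise Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For two matroids on $n$ elements whose largest common independent set has size $r$, the best published bound for finding such a set is $\tO(n\sqrt r)$ rank queries. We give a zero-error randomized algorithm that makes $\tO(n+r\min\{\sqrt n,r^{2/3}\})$ rank queries in expectation. This is optimal up to logarithmic factors whenever $r\le n^{3/5}$.

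The algorithm follows the two-oracle paradigm, in which the guesses of a free \emph{dirty} oracle are checked in bulk against a \emph{clean} one. It needs no dirty oracle as input, however: it learns one while it runs. The analysis rests on an exchange theorem that holds in every matroid. We also obtain a $(1-\varepsilon)$-approximation with $\tO(n+r/\varepsilon^2)$ rank queries, and error-dependent and robust bounds for the case that a dirty oracle is supplied.
\end{abstract}

\section{Introduction}

We study the number of oracle calls needed for \emph{matroid intersection}, the problem of finding a largest set that is independent in two given matroids. It contains bipartite matching, arborescences and the packing of spanning trees as special cases.

Eberle, Hommelsheim, Lindermayr, Liu, Megow and Schl\"oter~\cite{EHLLMS} proposed to save calls to an expensive \emph{clean} matroid oracle by consulting a free but unreliable \emph{dirty} oracle. For a single matroid this works very well. One rank query checks many guesses at once, so binary search repairs a guessed basis at logarithmic cost per mistake. For matroid intersection they obtain a warm start, and an exact algorithm for partition matroids and dirty oracles with one-sided errors.

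The general problem is expensive because its dual solutions involve every element. Optimality is certified by two flats, one from each matroid, that together cover the ground set. Known algorithms work through many candidate dual solutions and examine all $n$ elements again and again. This is why the published bounds multiply $n$ by a power of the optimum $r$. A dirty oracle that guesses which flat contains each element would remove this cost.

We show that such an oracle can be learned on every instance. After a polylogarithmic amortized number of queries per element, the remaining cost no longer depends polynomially on $n$.

\subsection{Our results}

Throughout, $\tO$ hides factors polylogarithmic in $n$.

\begin{enumerate}
\item \textbf{Exact algorithm:} There is a zero-error randomized algorithm for matroid intersection that uses
\[
\tO\bigl(n+r\cdot\min\{\sqrt n,\;r^{2/3}\}\bigr)
\]
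rank queries in expectation (Theorem~\ref{thm:main}).
\end{enumerate}

Up to logarithmic factors, this is never worse than the bound $\tO(n\sqrt r)$ of Chakrabarty, Lee, Sidford, Singla and Wong~\cite{CLSSW}. It is polynomially better whenever $n^{\delta}\le r\le n^{1-\delta}$ for a constant $\delta>0$. For $r\le n^{3/5}$ it is $\tO(n)$, and $\Omega(n)$ queries are necessary (Appendix~\ref{app:lb}). For $r=\Theta(n)$ it gives no improvement.

\begin{enumerate}
\item[2.] \textbf{Approximation:} A $(1-\varepsilon)$-approximation can be found with $\tO(n+r/\varepsilon^2)$ rank queries (Theorem~\ref{thm:apx}). The term linear in $n$ is free of $\varepsilon$, whereas the best published bounds contain $n/\varepsilon$.
\item[3.] \textbf{Two-oracle algorithms:} If a dirty oracle with error $\eta$ is supplied, then $\tO(n+r\min\{\eta,\sqrt n,r^{2/3}\})$ clean rank queries suffice for arbitrary matroids (Section~\ref{sec:given}). If the clean instance can be described with $d$ bits given the dirty one, then $O(d+1)$ suffice (Section~\ref{sec:short}).
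\end{enumerate}

The first two results and the bound in terms of $\eta$ rest on a structural statement. For independent sets $I,J$ of a matroid, let the \emph{gap} of a set $X$ be $2\rk(X)-|I\cap X|-|J\cap X|$.

\begin{enumerate}
\item[4.] \textbf{Exchange theorem:} Each element of $J$ can be given a random \emph{twin}, which is an element of $I$ or a dummy, such that every set $X$ separates in expectation only $O(\log^3|I\cup J|)\cdot\gap(X)$ elements from their twins (Theorem~\ref{thm:twins}).
\end{enumerate}

We apply this with the current solution as $I$ and an unknown better solution as $J$. Every element tries to learn a twin, and the dirty oracle answers for it as the twin would. Elements for which learning keeps failing are examined less and less often. The exchange theorem shows that this does not hide the elements of $J$.

\subsection{Further related work}

\noindent\textbf{Matroid intersection.} Edmonds~\cite{Edm} solved the problem. The binary-search technique of~\cite{CLSSW,Ngu} underlies the recent query bounds. With rank queries, $O(n\log n/\varepsilon)$ suffice for a $(1-\varepsilon)$-approximation~\cite{CLSSW,HK}, and the exact bound $\tO(n\sqrt r)$ also holds for a dynamic oracle~\cite{BMNT}. With the weaker independence oracle, the best published exact bound is $\tO(nr^{3/4})$~\cite{BBMN,Bli}. Sakaue and Oki~\cite{SO} use predictions to warm-start the weighted problem.

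\smallskip\noindent\textbf{Sparsification and auctions.} The closest work is that of Quanrud~\cite{Qua}, which builds on Assadi's matching algorithm~\cite{Ass} and on Clarkson's reweighting~\cite{Cla}. It reduces approximation to $\tO(1/\varepsilon)$ small sampled instances and scans all elements after each of them. Blikstad and Tu~\cite{BT} obtain $\tO(n/\varepsilon+r/\varepsilon^5)$ independence queries in this way. Section~\ref{sec:large} uses the same outer loop, but removes the scans. Our auction is a variant of known ones~\cite{FZ,SI,BT,HK}. Its element-dependent step sizes resemble the weighted push-relabel algorithm of~\cite{BBST}.

\smallskip\noindent\textbf{Other ideas we use.} The induction in Lemma~\ref{lem:atoms} is Razborov's argument that submodular complexity measures of Boolean functions are small~\cite{Raz}. That argument needs sets and their complements to be cheap. We obtain cheap complements by an offset, inspired by Berkowitz's treatment of slice functions~\cite{Ber}. Twins are learned by the halving algorithm~\cite{Lit}.

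\subsection{Preliminaries}

\noindent\textbf{Matroids.} We are given matroids $\cM_i=(E,\cI_i)$ for $i=1,2$, with $n=|E|\ge2$, rank functions $\rk_i$ and closure operators $\cl_i$. A rank query returns $\rk_i(X)$. The optimum is $r$, and the \emph{deficit} of a common independent set $I$ is $r-|I|$.

A maximal common independent set is found with $2n$ queries and has at least $r/2$ elements. Let $R$ be twice its size, so $r\le R\le2r$. The case $r=0$ is trivial, so we assume $R\ge2$. We truncate both matroids to rank at most $R$, which changes no common independent set.

\smallskip\noindent\textbf{Pairs of flats.} A \emph{pair} $F=(F_1,F_2)$ consists of a flat $F_i$ of each $\cM_i$. Its \emph{value} is $\val(F)=\rk_1(F_1)+\rk_2(F_2)$. An element is \emph{uncovered} if it lies in neither flat. Every common independent set $J$ satisfies
\begin{equation}\label{eq:weak}
|J\setminus(F_1\cup F_2)|\ \ge\ |J|-\val(F).
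\end{equation}
We store a flat by a basis, so one rank query tests whether an arbitrary set is contained in it.

\smallskip\noindent\textbf{Augmenting paths.} Let $I\in\cI_1\cap\cI_2$. For $u\in I$ and $v\notin I$, the \emph{exchange graph} of $I$ has the arc $(u,v)$ if $I-u+v\in\cI_1$ and the arc $(v,u)$ if $I-u+v\in\cI_2$. The element $v$ is a \emph{source} if $I+v\in\cI_1$ and a \emph{sink} if $I+v\in\cI_2$. The set $I$ is maximum if and only if no source reaches a sink, and otherwise a shortest such path yields a common independent set of size $|I|+1$~\cite[Chapter~41]{Sch}. On a ground set of $m$ elements, breadth-first search with binary search finds this path, or shows that none exists, with $O(m\log m)$ rank queries~\cite{CLSSW}.

\subsection{Discussion of the model}

As in~\cite{EHLLMS}, we count only clean queries and make no attempt to optimize the computation between them. Our learned dirty oracle is a table kept by the algorithm, so consulting it is free. The rank oracle is essential to our approach, because a single query certifies that many elements lie in a flat. We claim nothing for independence oracles.

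\subsection{Organization of the paper}

Section~\ref{sec:warm} shows how a perfect dirty oracle would be used. Section~\ref{sec:learn} proves the exchange theorem and shows how to learn a dirty oracle. Section~\ref{sec:main} gives the algorithms, and Section~\ref{sec:ext} treats extensions. The appendix contains the lower bound and one omitted proof.

\section{Warm-up: augmenting with a perfect dirty oracle}\label{sec:warm}

To augment a solution, it suffices to find a few uncovered elements.

\begin{lemma}\label{lem:search}
Let $I$ and $I_0$ be common independent sets. There is a search that repeatedly presents a pair $F$ of value $|I|$, together with the set $F_1\cap I_0$, and asks for an uncovered element. After at most $R+1$ answers it returns a common independent set of size $|I|+1$. The search itself uses $O(R\log n)$ rank queries.
\end{lemma}

\begin{proof}
Maintain a set $S\subseteq I$, initially empty, and present $F=(\cl_1(I\setminus S),\cl_2(S))$. An answer $v$ lies outside $I$. As $v\notin\cl_1(I\setminus S)$, it is a source or has an arc from $S$. As $v\notin\cl_2(S)$, it is a sink or has an arc to some $u\in I\setminus S$. In the latter case we find such a $u$ by binary search and add it to $S$.

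By induction, all answers and all elements of $S$ are reachable from a source within the subgraph induced by $I$ and the answers. After at most $R+1$ answers we meet a sink. We then compute an augmenting path on these at most $2R+1$ elements.

The flat $F_1$ only shrinks. We compute $F_1\cap I_0$ once with $|I_0|$ queries. After each change, binary search finds the elements that have left, with $O(\log n)$ queries each and one final query.
\end{proof}

Now suppose that a dirty oracle guesses for every element whether it lies in $F_1$. Call $v$ \emph{confirmed} if it is guessed inside and $v\in F_1$, or if it is guessed outside and $v\in F_2$. An uncovered element is never confirmed. A covered element is unconfirmed only if its guess is wrong.

\begin{lemma}\label{lem:confirm}
Given a list of elements, $O(\log n)$ rank queries find the first unconfirmed one or show that there is none.
\end{lemma}

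\begin{proof}
A prefix is entirely confirmed if and only if its elements guessed inside lie in $F_1$ and its other elements lie in $F_2$. Two queries decide this, so binary search applies.
\end{proof}

With a perfect dirty oracle, an augmentation therefore costs $O(R\log n)$ queries instead of $O(n\log n)$. Each wrong guess adds $O(\log n)$.

\section{Learning a dirty oracle}\label{sec:learn}

\subsection{An exchange theorem}

Fix a matroid with rank function $\rk$ and independent sets $I,J$ of size at most $R$. Define
\[
\gap(X)=2\rk(X)-|I\cap X|-|J\cap X|\ \ge 0 .
\]
Let $\bot$ be a dummy element that belongs to no set $X$. A set \emph{separates} two elements if it contains exactly one of them.

\begin{theorem}\label{thm:twins}
There are a number $\alpha=O(\log^3R)$, depending only on $R$, and a random map $\tau\colon I\cup J\to I\cup\{\bot\}$ such that every set $X$ satisfies
\[
\Ex\,\bigl|\{v\in I\cup J: X\text{ separates $v$ and }\tau(v)\}\bigr|\ \le\ \alpha\cdot\gap(X).
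\]
\end{theorem}

Intersecting $X$ with $I\cup J$ does not change the left side and does not increase the right side. We therefore assume that the ground set is $I\cup J$. We first treat a fixed list of sets. Let $q=\lceil2\log_2(2R)\rceil$ and $c=8+12q$.

\begin{lemma}\label{lem:atoms}
Let $X_1,\dots,X_N$ be sets and $D=\sum_j\gap(X_j)$. For all but at most $cD$ elements $v\in J$, there is a $u\in I\cup\{\bot\}$ that no $X_j$ separates from $v$.
\end{lemma}

\begin{proof}
For a nonnegative integer vector $y$, put $\gap(y)=\sum_{t\ge1}\gap(\{v:y_v\ge t\})$. By the greedy algorithm, $\gap(y)=2\rho(y)-y(I)-y(J)$, where $\rho(y)$ is the largest $y$-weight of an independent set. This gives three facts.
\begin{enumerate}
\item[(a)] $\gap(y)\ge|y(J)-y(I)|$, because $\rho(y)\ge\max\{y(I),y(J)\}$.
\item[(b)] $\gap(y+y')\le\gap(y)+\gap(y')$, because $\rho$ is a maximum of linear functions.
\item[(c)] $\gap(\lceil y/2\rceil)+\gap(\lfloor y/2\rfloor)=\gap(y)$, because the two vectors have the odd and the even level sets of $y$, respectively.
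\end{enumerate}
Let $Y=\sum_j\one_{X_j}$ and $U=\bigcup_jX_j$. Then $\gap(U)\le\gap(Y)\le D$. For $S\subseteq U$ define
\[
f(S)=\gap(Y+\one_S).
\]
The level sets of $Y+\one_S$ are $\{Y\ge t\}\cup(\{Y=t-1\}\cap S)$. Hence $f$ is submodular and nonnegative. Moreover, $f(\emptyset)\le D$ and $f(U)\le2D$.

\emph{Parity sets are cheap, and so are their complements.} For $P\subseteq\{1,\dots,N\}$, let $y=\sum_{j\in P}\one_{X_j}$ and let $C$ be the set on which $y$ is odd. Then
\[
Y+\one_C=(Y-y)+2\lceil y/2\rceil,\qquad Y+\one_{U\setminus C}=(Y-y)+2\lfloor y/2\rfloor+\one_U .
\]
By (b) and (c),
\begin{equation}\label{eq:parity}
f(C)+f(U\setminus C)\le2\gap(Y-y)+2\gap(y)+\gap(U)\le3D .
\end{equation}

\emph{Few parity sets separate everything.} Partition $U$ into \emph{atoms}, the classes of elements that lie in the same sets $X_j$. Every parity set is a union of atoms. For a uniformly random $P$, it separates two given atoms with probability $1/2$. There are fewer than $(2R)^2\le2^q$ pairs of atoms, so some $q$ parity sets together separate all of them.

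\emph{Random unions of atoms are cheap.} For a partition $\mathcal P$ of $U$, let $\Psi(\mathcal P)=\Ex f(S)$, where $S$ is a uniformly random union of its parts. Then $\Psi(\{U\})\le\frac32D$. Refine $\mathcal P$ by a parity set $C$ to obtain $\mathcal P'$. If $S_1,S_2$ are independent random unions for $\mathcal P$, then $(S_1\cap C)\cup(S_2\setminus C)$ is a random union for $\mathcal P'$. By submodularity and nonnegativity,
\[
\Psi(\mathcal P')\le\Ex\bigl[f(S_1\cap C)+f(S_2\setminus C)\bigr]=\Ex\bigl[f(S_1\cap C)+f(S_1\setminus C)\bigr].
\]
For every $S\subseteq U$, submodularity also gives
\begin{align*}
f(S\cap C)+f(S\cup C)&\le f(S)+f(C),\\
f(S\setminus C)+f(U)&\le f(S\cup C)+f(U\setminus C).
\end{align*}
Adding these and using \eqref{eq:parity} yields $\Psi(\mathcal P')\le\Psi(\mathcal P)+3D$. After $q$ refinements, a uniformly random union $S$ of atoms satisfies $\Ex f(S)\le(\frac32+3q)D$.

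\emph{Conclusion.} Let $A\subseteq J\setminus I$ be the union of the atoms that miss $I$. Elements of $J\setminus U$ can use $u=\bot$, so it remains to bound $|A|$. The set $S'=S\triangle(U\setminus A)$ is also a uniformly random union of atoms, and $S\cap S'=S\cap A$. Thus $\Ex f(S\cap A)\le(3+6q)D$. By (a), applied to $Y+\one_{S\cap A}$ and then to $Y$,
\[
f(S\cap A)\ge Y(J)-Y(I)+|S\cap A|\ge|S\cap A|-D .
\]
Since $\Ex|S\cap A|=|A|/2$, we obtain $|A|\le(8+12q)D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twins}]
Let $\beta=1+\ln(2R+2)$ and $\alpha=2c\beta(1+\ln R)$. By the minimax theorem, it suffices to give, for every distribution of a random set $X$, one map $\tau$ for which the expected number of separated pairs is at most $\alpha G$, where $G=\Ex\gap(X)$.

Let $\tau$ fix $I$. For $v\in J\setminus I$, let $\tau(v)\in I\cup\{\bot\}$ minimize the probability of being separated from $v$. Sort these minimum probabilities as $d_1\ge d_2\ge\cdots$. Fix $i$ with $d_i>0$ and draw $N=\lceil\ln(2R+2)/d_i\rceil\le\beta/d_i$ independent copies of $X$. Each of the first $i$ elements is separated from all members of $I\cup\{\bot\}$ with probability at least $1-(R+1)e^{-d_iN}\ge1/2$. Taking expectations in Lemma~\ref{lem:atoms} gives $i/2\le cNG$. Hence $d_i\le2c\beta G/i$, and summing over $i\le R$ proves the claim.
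\end{proof}

\subsection{The finder}

We now describe a procedure, the \emph{finder}, that reports uncovered elements. It is initialized with a common independent set $I_0$ and an integer horizon $T\ge1$. It keeps a clock, which starts at $0$ and serves only to schedule the elements. For every $v\in E$ it stores
\begin{itemize}
\item a list $K_v$ of possible twins, initially $I_0\cup\{\bot\}$, and
\item a \emph{delay} $\ell_v$, initially $1$.
\end{itemize}
Its dirty oracle guesses $v\in F_1$ if and only if at least half of $K_v$ lies in $F_1$. Let $\gamma=1/(8\alpha)$, with $\alpha$ from Theorem~\ref{thm:twins}.

Before each step, the caller supplies a pair $F$, the set $F_1\cap I_0$, a set of \emph{muted} elements, and a deadline that is at most $T$. These may depend on the entire history. One step is as follows.

\begin{enumerate}
\item Every unmuted element $v$ draws an independent exponential \emph{alarm} with mean $\ell_v$. Find the unconfirmed element $v$ with the smallest alarm, using Lemma~\ref{lem:confirm}.
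\item If there is none, or if its alarm would ring after the deadline, set the clock to the deadline and end the step. Otherwise advance the clock by the alarm. We say that $v$ \emph{fires}. Query whether $v\in F_1$ and whether $v\in F_2$.
\item If $v$ is uncovered, \emph{report} it and halve $\ell_v$.
\item Otherwise the guess for $v$ was wrong. Delete from $K_v$ all members that $F_1$ separates from $v$. If $K_v$ becomes empty, \emph{refill} it to $I_0\cup\{\bot\}$ and multiply $\ell_v$ by $1+\gamma$.
\end{enumerate}

A step costs $O(\log n)$ rank queries. Let $\Lambda$ be the sum of $1/\ell_v$ over the unconfirmed unmuted elements, and let $s$ be the time left until the deadline. The expected duration of the step is $\Delta=(1-e^{-\Lambda s})/\Lambda$, or $\Delta=s$ if $\Lambda=0$. Therefore
\begin{equation}\label{eq:rate}
\Pr[v\text{ fires}]=\Delta/\ell_v\qquad\text{for every unconfirmed unmuted }v .
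\end{equation}

The first lemma says that wrong guesses are cheap.

\begin{lemma}\label{lem:cost}
If $T$ is polynomial in $n$ and the expected number of reports is $P$, then the expected number of firings is $\tO(n+P)$.
\end{lemma}

\begin{proof}
Fix an element $v$, and let $P_v$ be its number of reports. A firing of $v$ that is not a report deletes at least half of $K_v$. So at most $1+\log_2(R+1)$ such firings pass until the next refill, and it suffices to count refills.

By \eqref{eq:rate}, the expected number of firings at which $\ell_v\ge T$ is at most $1$. Suppose that $z\ge1$ refills take place with $\ell_v<T$. Immediately after the $z$th of them, $(1+\gamma)^z2^{-P_v}\le\ell_v<2T$. Since $\log_2(1+\gamma)\ge\gamma$, we get $z\le(\log_2(2T)+P_v)/\gamma$. Summing over $v$ proves the lemma.
\end{proof}

The second lemma says that the clock cannot run for long on pairs of small value. Let $t^*\le T$ be the final reading of the clock, and let $F(t)$ be the pair in use at time $t$.

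\begin{lemma}\label{lem:progress}
Let $g\ge1$ be an integer, and let $J$ be a common independent set of size $|I_0|+2g-1$. Let $m(t)$ be the number of muted elements of $I_0\cup J$ at time $t$. Assume that the expected number of reports is finite. Then
\[
\frac g4\,\Ex[t^*]\ \le\ 2R+\frac12\,\Ex\int_0^{t^*}\Bigl(m(t)+\val(F(t))-(|I_0|+g-1)\Bigr)\,dt .
\]
\end{lemma}

\begin{proof}
Let $\tau$ be the random map of Theorem~\ref{thm:twins} for $\cM_1$, $I_0$ and $J$. It is independent of the algorithm and appears only in the analysis. For $v\in I_0\cup J$, put
\[
\varphi_v=\begin{cases}\ell_v&\text{if }\tau(v)\in K_v,\\(1+\gamma)\ell_v&\text{otherwise,}\end{cases}
\qquad\qquad\Phi=\Ex_\tau\sum_{v\in I_0\cup J}\varphi_v .
\]
The potential $\Phi$ is a nonnegative function of the state of the finder, and initially $\Phi\le2R$.

A report of $v$ decreases $\varphi_v$ by at least $\ell_v/2$. Consider any other firing of $v$. If it deletes $\tau(v)$ from $K_v$, then $F_1$ separates $v$ and $\tau(v)$, and $\varphi_v$ increases by $\gamma\ell_v$, whether or not a refill follows. In all other cases $\varphi_v$ is unchanged. In particular, this holds for a refill when $\tau(v)$ was deleted earlier.

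Fix a step. Let $u$ be the number of uncovered elements of $I_0\cup J$, and let $m$ be the number of its muted elements. Write $\gap_i$ for the gap in $\cM_i$ with respect to $I_0$ and $J$. By \eqref{eq:rate} and Theorem~\ref{thm:twins}, the expected change of $\Phi$ is at most $\Delta\cdot\xi$, where
\[
\xi=\gamma\alpha\gap_1(F_1)-\tfrac12(u-m).
\]
Every covered element lies in $F_1$ or in $F_2$, so
\[
\gap_1(F_1)\le\gap_1(F_1)+\gap_2(F_2)\le2\val(F)-|I_0|-|J|+2u .
\]
We use $\gamma\alpha=1/8$, then $u\ge|J|-\val(F)$ from \eqref{eq:weak}, and finally $|J|=|I_0|+2g-1$:
\begin{align*}
\xi&\le\tfrac18\bigl(2\val(F)-|I_0|-|J|\bigr)-\tfrac14u+\tfrac12m\\
&\le\tfrac12\val(F)-\tfrac18|I_0|-\tfrac38|J|+\tfrac12m\\
&\le-\tfrac g4+\tfrac12\bigl(m+\val(F)-(|I_0|+g-1)\bigr).
\end{align*}
Sum the expected changes over the first $N$ steps and use $\Phi\ge0$. This gives the claimed inequality with $t^*$ replaced by the clock after at most $N$ steps. The integrand and the clock are bounded, so we may let $N\to\infty$.
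\end{proof}

\section{Computing a largest common independent set}\label{sec:main}

Our algorithm is built from \emph{attempts}. An attempt receives a common independent set $I_0$ and an integer $g$ with $1\le g\le R$. It starts a fresh finder with horizon
\[
T=\bigl\lceil8R\,(2+\log_2(en))/g\bigr\rceil .
\]
It stops and \emph{succeeds} as soon as it finds a common independent set of size at least $|I_0|+g$. It \emph{fails} if the clock reaches $T$. In both cases it returns the largest common independent set that it has seen.

We call an attempt \emph{reliable} if it succeeds with probability at least $1/2$ whenever $I_0$ has deficit at least $2g-1$. By Markov's inequality, it suffices that $\Ex[t^*]\le T/2$ in this case. We give two reliable attempts.

\subsection{Small deficits}

\begin{lemma}\label{lem:small}
There is a reliable attempt that uses $\tO(n+R\cdot\Ex[a])$ rank queries in expectation, where $a\le g$ is the amount by which it enlarges $I_0$.
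\end{lemma}

\begin{proof}
Starting from $I_0$, run the search of Lemma~\ref{lem:search} repeatedly. Answer its requests by running the finder until the next report, with deadline $T$ and no muted elements. There are at most $(a+1)(R+1)$ reports. The query bound follows from Lemmas~\ref{lem:search} and~\ref{lem:cost}.

Every presented pair has value at most $|I_0|+g-1$. If the deficit is at least $2g-1$, then Lemma~\ref{lem:progress} gives $\Ex[t^*]\le8R/g\le T/2$.
\end{proof}

\subsection{An auction with random step sizes}

For large $g$ we cannot afford $g$ searches. Instead we compute pairs of small value that cover almost all of a given distribution on $E$. We use an auction in which every element has its own precision. Let $H\ge2$ be a power of two that is polynomial in $n$.

\begin{lemma}\label{lem:auction}
Let $V\subseteq E$, and give each $v\in V$ a step $s_v\in\{1,2,4,\dots,H/2\}$. With $O(\log n\cdot\sum_{v\in V}H/s_v)$ rank queries, one can compute a common independent set $I$ and pairs $F^1,\dots,F^H$ such that
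\begin{enumerate}
\item[(i)] the average value of the pairs is at most $|I|$;
\item[(ii)] each $v\in V$ is uncovered in at most $s_v$ of the pairs;
\item[(iii)] the sequence of pairs belongs to a family of size at most $\Gamma=(n(H+1)+1)^{2R}$ that does not depend on $V$ or on the steps.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $v\in V$ has two prices, initially $a_v=H-s_v$ and $b_v=0$. Let $B_1$ be the greedy basis of $V$ in $\cM_1$ for the prices $a$. Let $B_2$ be the greedy basis of $\{v\in V:b_v>0\}$ in $\cM_2$ for the prices $b$. In both cases the elements are ordered by decreasing price, with ties broken by a fixed order. While some $v\in B_1\setminus B_2$ has $a_v>0$, do the following:
\begin{quote}
If $a_v+b_v<H$, raise $b_v$ by $s_v$. Otherwise lower $a_v$ by $s_v$.
\end{quote}
The prices of $v$ are multiples of $s_v$ in $[0,H]$, and $a_v+b_v\in\{H-s_v,H\}$ always holds. So $v$ is updated at most $2H/s_v$ times.

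An element belongs to a greedy basis if and only if its predecessors do not span it. Raising $b_v$ therefore lets no other element enter $B_2$, and lowering $a_v$ makes no other element leave $B_1$. As $v\in B_1\setminus B_2$, the inclusion $B_2\subseteq B_1$ is preserved.

After raising $b_v$, we add $v$ to $B_2$ and delete the last element of the resulting circuit, if there is one. After lowering $a_v$, we replace $v$ in $B_1$ by the first element of $V$ that $B_1-v$ does not span; this may be $v$ itself. Each update is one binary search.

At termination, let $I=B_2$, and for $h=1,\dots,H$ let
\[
F^h=\bigl(\cl_1\{v\in B_1:a_v\ge h\},\ \cl_2\{v\in B_2:b_v>H-h\}\bigr).
\]
All elements of $B_1\setminus B_2$ have $a_v=0$. Hence
\[
\sum_h\val(F^h)=a(B_1)+b(B_2)=\sum_{v\in I}(a_v+b_v)\le H|I|,
\]
which is (i). By the greedy property, $v\in V$ is covered if $h\le a_v$ or $h>H-b_v$. This leaves $H-a_v-b_v\le s_v$ indices and proves (ii). Finally, the pairs are determined by two sets of at most $R$ priced elements, which proves (iii).
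\end{proof}

We now give small steps to few sampled elements and large steps to many.

\begin{lemma}\label{lem:sample}
Given a distribution $p$ on $E$, one can compute with $\tO(RH)$ rank queries a common independent set $I$ and pairs $F^1,\dots,F^H$ of average value at most $|I|$, with the following property. For a uniformly random index $h$, the expected $p$-mass of the elements uncovered in $F^h$ is at most $(2+\log_2H)/H$. The expectation is over $h$ and the coins of the algorithm.
\end{lemma}

\begin{proof}
Let $\kappa=\lceil\ln(\Gamma H^2)\rceil=\tO(R)$. For $j=0,\dots,\log_2H-1$, draw a batch of $2^j\kappa$ independent samples from $p$. Let $V$ be the set of all samples, and let $s_v=2^j$ for the least $j$ whose batch contains $v$. Apply Lemma~\ref{lem:auction}. The query bound follows from $\sum_vH/s_v\le\kappa H\log_2H$.

For a sequence of pairs, let $d(v)$ be the number of pairs in which $v$ is uncovered. Fix a sequence from the family in (iii) and an index $j$ with $p(\{d>2^j\})>2^{-j}$. Batch $j$ misses the set $\{d>2^j\}$ with probability at most $e^{-\kappa}$. By (ii), the sequence can be the output only if this happens. By a union bound, with probability at least $1-1/H$ the output satisfies $p(\{d>2^j\})\le2^{-j}$ for all $j$.

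Since $d(v)\le H$, we have $d(v)\le1+\sum_j2^j\cdot\one[d(v)>2^j]$. So the $p$-average of $d$ is then at most $1+\log_2H$. In the remaining case it is at most $H$. Its expectation is thus at most $2+\log_2H$.
\end{proof}

\subsection{Large deficits}\label{sec:large}

\begin{lemma}\label{lem:large}
There is a reliable attempt that uses $\tO(n+R^3/g^2)$ rank queries in expectation.
\end{lemma}

\begin{proof}
Let $H$ be the least power of two with $(2+\log_2H)/H\le1/T$, so that $H=\tO(T)$. Give every element the weight $w_v=1$. For $t=1,\dots,T$, play the following round.
\begin{enumerate}
\item Apply Lemma~\ref{lem:sample} to the distribution proportional to $w$. If $|I|\ge|I_0|+g$, stop with success.
\item Let $F=F^h$ for a uniformly random $h$, and compute $F_1\cap I_0$ with $|I_0|$ queries.
\item Unmute all elements and run the finder on $F$ until the clock reads $t$. Whenever an element is reported, double its weight and mute it for the rest of the round.
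\end{enumerate}

Let $W$ be the total weight at the end. In one round, the total weight grows by at most the weight of the uncovered elements. By Lemma~\ref{lem:sample}, $\Ex W\le n(1+1/T)^T\le en$. Every element is reported at most $\log_2W$ times, and $\Ex\log_2W\le\log_2(en)$ by Jensen's inequality.

Consequently the expected number of reports is $\tO(n)$. By Lemma~\ref{lem:cost}, the finder uses $\tO(n+T)=\tO(n)$ queries in expectation. The other work costs $\tO(RH)$ per round, which is $\tO(RT^2)=\tO(R^3/g^2)$ in total.

Suppose that the deficit is at least $2g-1$, and apply Lemma~\ref{lem:progress}. A report mutes its element for at most one unit of time, so $\Ex\int m(t)\,dt\le2R\log_2(en)$. A round that passes its first step lasts exactly one unit of time, whichever $h$ is chosen. Conditioned on everything before the choice of $h$, the expected value of its pair is at most $|I|\le|I_0|+g-1$. The remaining part of the integral therefore has nonpositive expectation. We conclude that
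\[
\Ex[t^*]\le\frac4g\bigl(2R+R\log_2(en)\bigr)\le T/2 .\qedhere
\]
\end{proof}

\subsection{Putting the attempts together}

Start from any common independent set, and let $g$ run through the powers of two, from the largest one not exceeding $R$ down to $1$. In \emph{stage} $g$, perform two blocks of $\lceil4\log_2n\rceil$ reliable attempts with parameter $g$. Each attempt starts from the largest set found so far.

\begin{lemma}\label{lem:stages}
With probability at least $1-1/n$, the deficit after stage $g$ is at most $2g-2$ for every $g$.
\end{lemma}

\begin{proof}
Except with probability $n^{-4}$, a block either reduces the deficit by at least $g$ or ends with deficit at most $2g-2$. There are at most $2(\log_2R+1)\le n^3$ blocks, so with probability at least $1-1/n$ this holds for all of them.

Before the first stage, the deficit is at most $R\le4g-2$. Before a later stage $g$, it is at most $2(2g)-2=4g-2$ by induction. The two blocks reduce this bound to $3g-2$ and then to $2g-2$.
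\end{proof}

After stage $1$, we run the standard augmenting-path algorithm on all of $E$ until it certifies optimality. The output is then always correct. By Lemma~\ref{lem:stages}, this costs $O(n\log n)\cdot(1+r/n)=O(n\log n)$ queries in expectation.

\begin{theorem}\label{thm:warm}
Given a common independent set of unknown deficit $k$, a largest one can be found with zero error and $\tO(n+rk)$ expected rank queries.
\end{theorem}

\begin{proof}
Use Lemma~\ref{lem:small} in all stages. There are $O(\log^2n)$ attempts, and together they enlarge the set by at most $k$.
\end{proof}

\begin{theorem}\label{thm:main}
A largest common independent set can be found with zero error and $\tO(n+r\min\{\sqrt n,r^{2/3}\})$ expected rank queries.
\end{theorem}

\begin{proof}
Suppose first that $R^{2/3}\le\sqrt n$. Use Lemma~\ref{lem:large} in the stages with $g\ge R^{2/3}$ and Lemma~\ref{lem:small} in the others. Each of the $O(\log^2n)$ attempts costs $\tO(n+R^{5/3})$ queries in expectation.

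Otherwise, apply Lemma~\ref{lem:auction} with $V=E$, unit steps, and the least power of two $H\ge\max\{2,R/\sqrt n\}$. This costs $\tO(n+R\sqrt n)$ queries. Summing \eqref{eq:weak} for an optimal $J$ over the $H$ pairs gives $Hr\le H|I|+r$. So $I$ has deficit at most $r/H\le\sqrt n$, and Theorem~\ref{thm:warm} finishes the computation.
\end{proof}

\begin{theorem}\label{thm:apx}
For $\varepsilon\in(0,1)$, a common independent set of size at least $(1-\varepsilon)r$ can be found with probability at least $1-1/n$, using $\tO(n+r/\varepsilon^2)$ expected rank queries.
\end{theorem}

\begin{proof}
Use Lemma~\ref{lem:large} in all stages, and stop after the first stage with $g\le\max\{1,\varepsilon R/4\}$. By Lemma~\ref{lem:stages}, the deficit is then at most $\varepsilon R/2\le\varepsilon r$ with the stated probability. All stages have $g\ge\varepsilon R/8$, which gives the query bound.
\end{proof}

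\section{Extensions and future work}\label{sec:ext}

\subsection{Supplied dirty oracles}\label{sec:given}

Suppose that we also have free access to two arbitrary dirty matroids on $E$. Let $s_d^*$ be their optimum. Let $\eta_r$ be the maximum, over all dirty optimal solutions, of the least number of deletions that makes the solution independent in both clean matroids. Eberle et al.~\cite[Section~4.3]{EHLLMS} find a clean common independent set of size at least $s_d^*-2\eta_r$ with $O(1+\eta_r\log n)$ clean queries. Its deficit is at most
\[
\eta=r-s_d^*+2\eta_r ,
\]
which is $0$ for a perfect dirty oracle. We apply Theorem~\ref{thm:warm} to this set and interleave the run with the algorithm of Theorem~\ref{thm:main}. This gives a bound that is both error-dependent and robust.

\begin{corollary}
For arbitrary clean and dirty matroids and unknown $\eta$, matroid intersection can be solved with zero error and $\tO(n+r\min\{\eta,\sqrt n,r^{2/3}\})$ expected clean rank queries.
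\end{corollary}

\subsection{Errors with short descriptions}\label{sec:short}

Even the term $n$ can be avoided if the dirty oracle is wrong in a structured way. Fix any prefix-free code whose words, together with the dirty matroids, describe pairs of matroids on $E$. For example, $O(k\log n)$ bits describe the reassignment of $k$ elements of partition matroids, or of $k$ edges of graphic matroids.

\begin{proposition}\label{prop:short}
There is a deterministic algorithm that solves matroid intersection with $O(d+1)$ clean rank queries whenever the clean pair has a description of length $d$. It does not need to know $d$.
\end{proposition}

The proof is in Appendix~\ref{app:short}. This algorithm uses unbounded computation and unboundedly many dirty queries.

\subsection{Open problems}

We have not determined the query complexity for $r>n^{3/5}$. The exponent $5/3$ arises because Lemma~\ref{lem:large} restarts its auction in every round. If the auction could be continued at a total cost of $\tO(R^2/g)$, the bound would become $\tO(n+r^{3/2})$. Nothing in this paper excludes $\tO(n)$ rank queries for all $r$. It also remains open whether a bound of the form $\tO(n+\mathrm{poly}(r))$ holds for independence oracles, where Lemma~\ref{lem:confirm} is not available.

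\appendix

\section{Lower bound}\label{app:lb}

The following standard reduction shows that the term $n$ in Theorem~\ref{thm:main} is necessary.

\begin{lemma}
Let $1\le r\le n/2$. Every randomized algorithm that distinguishes optimum $r$ from optimum $r-1$ with probability at least $2/3$ needs $\Omega(n)$ rank queries.
\end{lemma}

\begin{proof}
Let $Z$ be a set of $n-r+1$ elements, and let player $i\in\{1,2\}$ hold a set $A_i\subseteq Z$. In $\cM_i$, the elements of $A_i$ are parallel non-loops, those of $Z\setminus A_i$ are loops, and the $r-1$ elements outside $Z$ are coloops. The optimum is $r$ if $A_1\cap A_2\ne\emptyset$, and $r-1$ otherwise. Player $i$ can answer a rank query to $\cM_i$ by sending one bit. Deciding whether two subsets of $Z$ intersect requires $\Omega(|Z|)$ bits of randomized communication~\cite{KS}.
\end{proof}

\section{Proof omitted from Section~\ref{sec:ext}}\label{app:short}

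\begin{proof}[Proof of Proposition~\ref{prop:short}]
Give each described pair the weight $2^{-l}$, where $l$ is the length of its shortest description. By Kraft's inequality the total weight is at most $1$. Keep only the pairs that agree with all clean answers so far, and let $W$ be their total weight. The clean pair is never discarded, so $W\ge2^{-d}$.

Suppose that for some query no answer is supported by weight more than $3W/4$. We ask this query, and $W$ shrinks by a factor of at least $4/3$.

Otherwise every query has an answer supported by weight more than $3W/4$. These answers define functions $\widehat\rk_1$ and $\widehat\rk_2$. Each instance of a rank axiom involves at most four sets, so some remaining pair gives the majority answers on all of them. Hence both functions are matroid rank functions. By Edmonds' matroid intersection theorem~\cite{Edm}, there are sets $I$ and $X$ with
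\[
\widehat\rk_1(I)=\widehat\rk_2(I)=|I|=\widehat\rk_1(X)+\widehat\rk_2(E\setminus X).
\]
We ask these four queries to the clean oracles. If all answers are as predicted, then $I$ is a clean common independent set, and it is optimal by \eqref{eq:weak}. Otherwise $W$ shrinks by a factor of at least $4$.

Every iteration uses at most four queries, and there are $O(d+1)$ iterations.
\end{proof}

\end{document}
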